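\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Optimal computation trees for Knapsack]{Optimal computation trees for Knapsack\\
 and the arithmetic cost of point location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 We show that the Knapsack problem for $n$ real numbers has an algebraic
 computation tree of depth $O(n^2)$, every arithmetic operation and every
 comparison being counted.
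 This matches Ben-Or's lower bound of 1983.
 More generally, $O(d^2+d\log N+d\log W)$ operations locate a point among $N$
 hyperplanes in $\R^d$ whose coefficients are integers bounded by $W$.
 Arbitrary coefficients are harder.
 For $N\geq d^4$, we construct arrangements that require
 $\Omega(d^2\log N/\log d)$ operations, which is optimal up to a factor
 $O(\log^2 d)$.
\end{abstract}
\maketitle

%
\section*{Introduction}
%

The Knapsack problem asks whether some of the real numbers $x_1,\dotsc,x_n$ add up
to~$1$.
It is an instance of point location: given $N$ hyperplanes in $\R^d$ that are known
in advance, find the position of an input point with respect to each of them.
Dobkin and Lipton~\cite{DL78} showed that Knapsack needs $\Omega(n^2)$ linear tests.
In 1983, Ben-Or~\cite{BO83} extended this bound to algebraic computation trees,
which may use all arithmetic operations and pay one unit for each operation or
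comparison.

Meyer auf der Heide~\cite{MadH84} gave the first polynomial upper bound, with
$O(n^4\log n)$ linear tests.
Kane, Lovett, and Moran~\cite{KLM19} reduced the number of linear tests to
$n^2(\log n)^{O(1)}$, and Grigoriev~\cite{Gr00} showed that $O(n^2)$ tests suffice
if polynomials of any degree may be tested.
These bounds do not charge for computing the quantities that are tested.
Evaluating the linear forms of~\cite{KLM19} one after another takes about $n^3$
operations, and we know of no earlier bound $O(n^{3-\epsilon})$ in Ben-Or's model.

Our first result closes this gap.
Its upper bound is a special case of Theorem~\ref{T:integer}.\medskip

\noindent{\bf Theorem.}
{\em
 The least depth of an algebraic computation tree for the Knapsack problem in
 $n$ variables is $\Theta(n^2)$.}\medskip

Our trees use only additions, subtractions, multiplications by rational
constants, and sign tests.
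Like the earlier ones, they have exponential size and are built separately for
each $n$.

We repeatedly round the input to a finer grid, discard the hyperplanes that
pass far from the rounded point, and project to the span of the normals of
those that remain.
Rounding followed by reduction of dimension goes back to Meyer auf der
Heide~\cite{MadH84} and to Frank and Tardos~\cite{FT87}.
We choose the grids so that $O(d)$ roundings are enough for all dimensions
together, and so that these roundings have few possible outcomes when taken jointly.
Fredman's weighted search~\cite{Fr76} then carries them out at a cost
governed by the number of outcomes.\smallskip

We also consider hyperplanes with arbitrary real coefficients.
Meiser~\cite{Me93} showed that point location takes $d^{O(1)}\log N$ operations.
Ezra, Har-Peled, Kaplan, and Sharir~\cite{EHKS20} obtained query time
$O(d^3\log N)$ on a real RAM, while Ben-Or's method gives the lower bound
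$\Omega(d\log N)$ for $N\geq d^2$.
If only linear tests are counted and randomization is allowed, then
Hopkins, Kane, Lovett, and Mahajan~\cite{HKLM20} showed that the correct exponent of
$d$ is $1$.
When operations are counted, it is $2$.\medskip

\noindent{\bf Theorem.}
{\em
 Let $d\geq 4$ and $N\geq d^4$.
 The depth of algebraic computation trees needed for point location among $N$
 hyperplanes in $\R^d$ is, in the worst case,
 \[
    \Omega\Bigl(\frac{d^2\log N}{\log d}\Bigr)
    \qquad\mbox{and}\qquad O(d^2\log d\,\log N)\,.
 \]}

The upper bound is a modest refinement of the method of Ezra and
Sharir~\cite{ES19}, and the main point is the lower bound.
It applies to all deterministic real RAM data structures without a floor
operation, whatever their size.
It cannot be obtained by counting cells, as there are only $N^{O(d)}$ of them.
We instead force the tree to use many algebraically independent constants along one
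path.
Transcendence degree is a classical source of lower bounds, due to Motzkin and
Belaga (see~\cite[Ch.~5]{BCS97}), and infinitesimal inputs were used against
computation trees in~\cite{GK97}, for example.
We combine these with an adaptive adversary and Abhyankar's inequality.
We do not know how to remove the factor $\log^2 d$ between the two bounds.\medskip

Section 1 fixes the model.
In Section 2 we explain how to eliminate roundings from a tree.
Section 3 treats arrangements with integer coefficients, including Knapsack.
Section 4 treats real coefficients and is independent of Sections 2 and 3.

%
\section{Arrangements and computation trees}
%

Let $\calA\subset\R^d$ be a finite set of non-zero vectors, the normals to an
arrangement of hyperplanes through the origin.
The {\it sign vector} of $x\in\R^d$ is $(\sign(a\cdot x))_{a\in\calA}$.
Affine hyperplanes are handled by appending a coordinate equal to $1$.

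An {\it algebraic computation tree}~\cite{BO83} is a finite rooted tree that works
with real registers, the first $d$ of which hold the input $x$.
A {\it computation node} has one child.
It creates a register holding a real constant, or the sum, difference, product, or
quotient of two earlier registers, or the square root of one.
We require the operation to be defined for all inputs reaching the node.
A {\it test node} has three children and selects one according to the sign of a
register.
The tree {\it locates points in $\calA$} if every $x$ reaches a leaf labeled by
its sign vector.
Its {\it depth} is the largest number of internal nodes on a path from the root.
We call a tree {\it linear} if its only arithmetic is addition, subtraction, and
multiplication by constants.

A tree of depth $T$ is a data structure of size $2^{O(T)}$ with query time $O(T)$.
Conversely, consider a deterministic query algorithm on a real RAM with the above
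operations and no conversion of reals to integers.
Its integer registers are determined by the outcomes of earlier tests, and the
reals that it fetches from the data structure are constants.
If its query time is $T$, it therefore unfolds to a tree of depth $O(T)$.

We will use the following lower bound.\medskip

\noindent{\bf Ben-Or's Theorem}~\cite{BO83}{\bf .}
{\em
 Every algebraic computation tree that decides membership in
 $\{x\in\R^n\mid a\cdot x=1\mbox{ for some }a\in\{0,1\}^n\}$ has depth
 $\Omega(n^2)$.}\medskip

Logarithms are to base 2 and implied constants are absolute.
We write $\|x\|$ for the Euclidean norm and $x_V$ for the orthogonal projection of
$x$ to a subspace $V$.

%
\section{Trees with rounding}
%

A {\it tree with rounding} is a linear tree that may also have {\it rounding nodes}.
Such a node names two registers $y$ and $\delta$, where $\delta>0$ for all inputs
reaching it.
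Its children are indexed by finitely many integers, and the computation continues
at the child $\lfloor y/\delta\rfloor$, which must exist.
The following lemma is the weighted search of Fredman~\cite{Fr76} in the form we need.

\begin{lemma}\label{L:rounding}
 Suppose that a tree with rounding has depth $S$ and that at most $\Lambda$ of
 its leaves are reached by some input.
 Then there is an equivalent linear tree of depth $O(S+\log\Lambda)$, whose only
 new constants are integers.
\end{lemma}

\begin{proof}
 Let the weight $\omega(\nu)$ of a node $\nu$ be the number of reachable leaves
 in its subtree.
 At a rounding node $\nu$, keep an interval of candidate children, initially all
 of them.
 Choose a candidate $k$ such that the candidates less than $k$ carry at most half
 of the weight of all candidates, and so do those greater than $k$.
 The signs of $y-k\delta$ and $y-(k{+}1)\delta$ tell whether
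 $\lfloor y/\delta\rfloor$ is less than, equal to, or greater than $k$.
 Repeat until equality holds.

 Each repetition takes $O(1)$ nodes, and each but the last at least halves the
 weight of the candidates.
 Thus the correct child $\nu'$ is found after at most
 $1+\log(\omega(\nu)/\omega(\nu'))$ repetitions.
 Along any path these logarithms add up to at most $\log\Lambda$.
\end{proof}

%
\section{Upper bounds for integer arrangements}
%

Let $\calA\subset\Z^d$ consist of $N\geq1$ non-zero vectors whose entries have
absolute value at most $W$, an integer.

\begin{thm}\label{T:integer}
 There is a linear tree with rational constants that locates points in $\calA$ and
 has depth $O(d^2+d\log N+d\log W)$.
\end{thm}

Set $K:=4dW$, so that $K\geq 4$ and $\|a\|\leq\|a\|_1\leq K$ for $a\in\calA$.
Given $x\in\R^d$, start with $\calA_1:=\calA$ and $\delta_0:=\infty$.
For $j=1,2,\dotsc$, let $V_j$ be the span of $\calA_j$, let $r_j$ be its
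dimension, and set $p_j:=x_{V_j}$.
If $p_j=0$, stop.
Otherwise carry out {\it phase $j$}, which computes
 \begin{equation}\label{Eq:phase}
   \delta_j\ :=\ \tfrac{1}{K}\min\{\delta_{j-1},\|p_j\|_\infty\}
   \qquad\mbox{and}\qquad
   q_j\ :=\ \lfloor p_j/\delta_j\rfloor\ \in\ \Z^d\,,
 \end{equation}
rounding each coordinate, and then sets
 \[
   \calA_{j+1}\ :=\ \{a\in\calA_j\mid |a\cdot q_j|\leq K\}\,.
 \]

Write $\xi_j:=p_j/\delta_j$.
For $a\in\calA_j$ we have $a\cdot x=\delta_j\,a\cdot\xi_j$ and
$|a\cdot\xi_j-a\cdot q_j|\leq K$.
Thus $\sign(a\cdot x)=\sign(a\cdot q_j)$ if $a$ is discarded in phase $j$, while
$|a\cdot x|\leq 2K\delta_j$ if it is kept.
The vectors that remain when we stop are orthogonal to $x$.
Consequently, if we stop after $J$ phases, the {\it record} $(q_1,\dotsc,q_J)$
determines the sign vector of $x$.

In every phase we have
 \begin{equation}\label{Eq:invariant}
   \|\xi_j\|_\infty\ \geq\ K\qquad\mbox{and}\qquad
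   |a\cdot\xi_j|\ \leq\ 2K^2\quad\mbox{for}\quad a\in\calA_j\,.
 \end{equation}
The first inequality is immediate from~\eqref{Eq:phase}.
If $K\delta_j=\delta_{j-1}$, the second follows from
$|a\cdot x|\leq 2K\delta_{j-1}$.
Otherwise $\|\xi_j\|_\infty=K$, and so $|a\cdot\xi_j|\leq K^2$.

\begin{lemma}\label{L:phases}
 \
 \begin{enumerate}
  \item There are at most $4d{+}1$ phases, whatever the input.
  \item As $x$ ranges over $\R^d$, at most $2^{O(d^2)}N^dK^{4d}$ records occur.
 \end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~$\ref{T:integer}$]
 We implement the procedure as a tree with rounding, which is finite by
 Lemma~\ref{L:phases}.
 In phase $j$, computing $\delta_j$ takes $O(d)$ linear operations and tests, and
 finding $q_j$ takes $d$ rounding nodes.
 The path taken so far then determines $V_j$ and $V_{j+1}$.
 Fix an orthogonal basis of $V_j\cap V_{j+1}^\perp$ consisting of rational
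 vectors $b$.
 Then
 \[
    p_{j+1}\ =\ p_j\ -\ \sum_b \frac{b\cdot p_j}{b\cdot b}\,b
 \]
 is computed with $O(d(r_j-r_{j+1}))$ linear operations.
 Likewise $p_1$ is computed from $x$ with $O(d(d-r_1))$ operations.
 All projections together thus cost $O(d^2)$, and by Lemma~\ref{L:phases}(1) the
 tree has depth $O(d^2)$.

 A leaf is determined by the record and by the outcomes of $O(d^2)$ tests.
 By Lemma~\ref{L:phases}(2), at most $2^{O(d^2)}N^dK^{4d}$ leaves are reachable.
 As $d\log K=O(d^2+d\log W)$, Lemma~\ref{L:rounding} gives the theorem.
\end{proof}

\subsection{Proof of Lemma~\ref{L:phases}(1)}
Fix $x$.
For $\delta>0$, consider the Euclidean norm given by
$\|a\|_\delta^2:=\|a\|^2+(a\cdot x/\delta)^2$, which is familiar from the search
for integer relations by lattice reduction~\cite{LLL82}.
For a rational subspace $V$, let $\Phi(V,\delta)$ be the covolume of the lattice
$V\cap\Z^d$ in this norm, and let $\det V\geq1$ be its covolume in the standard
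norm.
Both are $1$ if $V=0$.
The two Gram matrices differ by a matrix of rank at most one, and the
determinant formula for such an update gives
 \begin{equation}\label{Eq:covolume}
   \Phi(V,\delta)\ =\ \det V\cdot\sqrt{1+\|x_V\|^2/\delta^2}\ \geq\ 1\,.
 \end{equation}

By~\eqref{Eq:invariant}, each $a\in\calA_j$ has
$\|a\|_{\delta_j}\leq K+2K^2\leq K^3$.
As these vectors span $V_j$, Hadamard's inequality gives
$\Phi(V_j,\delta_j)\leq K^{3r_j}$.
Similarly, a basis of $V_{j+1}\cap\Z^d$ and $r_j-r_{j+1}$ suitable vectors of
$\calA_j$ generate a sublattice of finite index in $V_j\cap\Z^d$, so that
 \begin{equation}\label{Eq:drop}
   \Phi(V_j,\delta_j)\ \leq\ K^{3(r_j-r_{j+1})}\,\Phi(V_{j+1},\delta_j)\,.
 \end{equation}

Suppose that phase $j{+}1$ takes place, and set $s:=\|\xi_{j+1}\|/K$, which is at
least $1$.
Since $\delta_j\geq K\delta_{j+1}$, we have $\|p_{j+1}\|/\delta_j\leq s$.
By~\eqref{Eq:covolume},
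 \begin{equation}\label{Eq:gain}
   \frac{\Phi(V_{j+1},\delta_j)}{\Phi(V_{j+1},\delta_{j+1})}
   \ \leq\ \sqrt{\frac{1+s^2}{1+K^2s^2}}\ \leq\ \frac{\sqrt2}{K}\ \leq\ K^{-3/4}\,.
 \end{equation}
If phases $1,\dotsc,J$ take place, then~\eqref{Eq:drop} and~\eqref{Eq:gain} give
 \[
   1\ \leq\ \Phi(V_1,\delta_1)\ \leq\
   K^{3(r_1-r_J)-\frac34(J-1)}\,\Phi(V_J,\delta_J)\ \leq\ K^{3d-\frac34(J-1)}\,,
 \]
and hence $J\leq 4d+1$.\qed

\subsection{Proof of Lemma~\ref{L:phases}(2)}
Consider an input with $J$ phases and set $r:=r_1$.
As the sets $\calA_j$ decrease, we may choose $a_1,\dotsc,a_r\in\calA$ so that,
for each $j\leq J{+}1$, the vectors $a_1,\dotsc,a_{r_j}$ lie in $\calA_j$ and
form a basis of $V_j$.
The {\it type} of the input consists of this list, the numbers
$J,r_1,\dotsc,r_{J+1}$, and the set of $j$ with $K\delta_j=\delta_{j-1}$.
By Lemma~\ref{L:phases}(1) there are at most $2^{O(d)}N^d$ types.
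We fix a type and show that it has at most $5^{dJ}K^{4d}$ records.

Let $e_1,\dotsc,e_r$ be the orthonormal vectors obtained from $a_1,\dotsc,a_r$ by the
Gram--Schmidt process, and set $h_i:=a_i\cdot e_i$.
Then
 \begin{equation}\label{Eq:heights}
   0\ <\ h_i\ \leq\ K\qquad\mbox{and}\qquad h_1h_2\dotsb h_r\ \geq\ 1\,,
 \end{equation}
the latter because the Gram determinant of the $a_i$ is a positive integer.

We count records backwards.
Suppose that $q_{j+1},\dotsc,q_J$ are known, and write
 \[
   \xi_j\ =\ \eta\ +\sum_{r_{j+1}<i\leq r_j}\theta_ie_i\,,
   \qquad\mbox{where}\quad \eta\ :=\ p_{j+1}/\delta_j\ \in\ V_{j+1}\,.
 \]
If $j=J$, then $\eta=0$.
If $j<J$ and $K\delta_{j+1}=\delta_j$, then $\eta=\xi_{j+1}/K$, and so
$\|\eta-q_{j+1}/K\|_\infty\leq1$.
In the remaining case $\|p_{j+1}\|_\infty<\delta_j$, and so $\|\eta\|_\infty<1$.
Thus $\eta$ is always within distance $1$ of a known vector in the maximum norm.

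Next we specify the integers $\lfloor d\theta_i\rfloor$ in increasing order of $i$.
We have
 \[
   h_i\theta_i\ =\ a_i\cdot\xi_j\ -\ a_i\cdot\eta\ -\
      \sum_{r_{j+1}<l<i}\theta_l\,(a_i\cdot e_l)\,.
 \]
The first term on the right has absolute value at most $2K^2$,
by~\eqref{Eq:invariant}.
The second is known up to an error of $K$.
So is the sum, since it has fewer than $d$ terms and each $\theta_l$ is already
known up to $1/d$.
Hence $\theta_i$ lies in a known interval of length
$(4K^2+4K)/h_i\leq 5K^2/h_i$, and the number of choices for
$\lfloor d\theta_i\rfloor$ is at most
 \[
    5dK^2/h_i+2\ \leq\ K^4/h_i\,.
 \]
Once these choices are made, $\xi_j$ is within distance $2$ of a known vector in
the maximum norm.
This leaves at most $5^d$ possibilities for $q_j$.

Each index $i$ is used for at most one $j$, and $K^4/h_i\geq 1$ for all $i$.
By~\eqref{Eq:heights}, the number of records of our type is at most
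 \[
    5^{dJ}\,\prod_{i=1}^r \frac{K^4}{h_i}\ \leq\ 5^{dJ}K^{4d}\,.
 \]
As $J\leq 4d+1$, this proves Lemma~\ref{L:phases}(2).\qed

\subsection{Concrete bounds for subset sums}

\begin{cor}\label{C:knapsack}
 The least depth of an algebraic computation tree for Knapsack in $n$ variables
 is $\Theta(n^2)$.
\end{cor}

\begin{proof}
 Apply Theorem~\ref{T:integer} to the $2^n$ vectors $(a,-1)$ with
 $a\in\{0,1\}^n$, and run the resulting tree on $(x,1)$.
 Here $d=n{+}1$ and $W=1$, so the depth is $O(n^2)$.
 The lower bound is Ben-Or's Theorem.
\end{proof}

Taking instead the non-zero vectors of $\{-1,0,1\}^n$ shows that $O(n^2)$
operations determine the order of all $2^n$ subset sums of $x$.
In particular, for any fixed non-empty $S\subset\{0,1\}^n$, a tree of depth $O(n^2)$
finds a point $a\in S$ that maximizes $a\cdot x$.

%
\section{Arrangements with real coefficients}
%

Let $T(d,N)$ be the least integer $T$ such that, for every $\calA\subset\R^d$ with
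$|\calA|\leq N$, some algebraic computation tree of depth at most $T$ locates
points in $\calA$.

\begin{thm}\label{T:real}
 Let $d\geq4$ and $N\geq 2$.
 \begin{enumerate}
  \item We have $T(d,N)=O(d^2\log d\,\log N)$, and linear trees achieve this bound.
  \item If $N\geq d^4$, then $T(d,N)=\Omega(d^2\log N/\log d)$.
 \end{enumerate}
\end{thm}

We prove the first assertion in Section~\ref{S:upper}.
The second comes from the following explicit bound.

\begin{thm}\label{T:lower}
 Let $c\geq2$ and $L\geq1$ be integers, and let $d\geq 2c$ and $N\geq c^{L+1}$.
 Then
 \[
    T(d,N)\ \geq\ \tfrac12\bigl(c(c{-}1)L-c^2\bigr)\,.
 \]
\end{thm}

To deduce Theorem~\ref{T:real}(2), take $c=\lfloor d/2\rfloor$ and
$L=\lfloor\log N/\log c\rfloor-1$.
Then $L\geq 3$ and $L\geq\log N/(2\log d)$, and the bound is at least $c^2L/12$.

We prove Theorem~\ref{T:lower} over the field $\calR$ of Hahn series
$f=\sum_\gamma f_\gamma t^\gamma$, with real coefficients and well-ordered sets of
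real exponents.
This field is real closed (see~\cite[\S4.3]{EP05}).
The valuation $v(f)$ is the least exponent in $f$, with $v(0)=\infty$, and the
sign of $f$ is that of its coefficient $f_{v(f)}$.
If $v(f)\geq0$, then $f_0\in\R$ is the {\it residue} of $f$.
For a subfield $G\subset\calR$, let $\overline{G}\subset\R$ be its field of
residues and let $\Gamma(G)\subset\R$ be the $\Q$-span of $v(G^\times)$.
Transcendence degrees are taken over $\Q$.\medskip

\noindent{\bf Abhyankar's Inequality}~\cite[\S3.4]{EP05}{\bf .}
{\em
 Every finitely generated subfield $G$ of $\calR$ satisfies
 $\ \dim_\Q\Gamma(G)+\trdeg\overline{G}\leq\trdeg G$.}\medskip

Set $T:=T(d,N)$.
Up to the values of their constants, there are only finitely many trees of depth
at most $T$ with leaves labeled by sign vectors of length at most $N$.
The assertion that every arrangement of at most $N$ hyperplanes in dimension $d$
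admits such a tree is thus a first-order sentence about ordered fields.
By Tarski's transfer principle~\cite[\S5.2]{BCR98} it holds over $\calR$, where
hyperplanes, inputs, and constants are all taken over $\calR$.

We now define the arrangement.
A {\it word} is a string of at most $L$ letters from $\{1,\dotsc,c\}$.
Order words first by length and then lexicographically.
For each $i=1,\dotsc,c$ and each non-empty word $w$, choose a vector
$\Delta_{i,w}\in\R^c$ and a real number $\gamma_{i,w}>0$.
We require that the entries of all the $\Delta_{i,w}$ be algebraically
independent over $\Q$, that all the $\gamma_{i,w}$ be linearly independent over
$\Q$, and that $\gamma_{i,w}$ increase with $w$ for each $i$.
For any word $w$, set
 \[
    m_{i,w}\ :=\ \sum_{w'} t^{\gamma_{i,w'}}\Delta_{i,w'}\ \in\ \calR^c\,,
 \]
the sum over the non-empty prefixes $w'$ of $w$, including $w$ itself.
Write the first $2c$ coordinates of the input as $(u,z)\in\calR^c\times\calR^c$,
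and set any others to $0$.
Our arrangement is given by the $c^{L+1}$ linear forms
 \begin{equation}\label{Eq:hard}
    z_i-m_{i,w}\cdot u\qquad\mbox{for}\quad i=1,\dotsc,c
    \quad\mbox{and}\quad w\mbox{ of length }L\,.
 \end{equation}

Fix a tree over $\calR$ of depth at most $T$ for this arrangement.
All of its constants, the $t^{\gamma_{i,w}}$, and the entries of the
$\Delta_{i,w}$ generate a countable field $H$.
Fix $u\in\R^c$ whose coordinates are algebraically independent over $\overline{H}$.
An adversary will choose $z$ while walking down the tree.

In a {\it position} of the adversary, each index $i$ has a non-empty word $s_i$
and is either {\it active} or {\it closed}.
If $i$ is active, set $\gamma_i:=\gamma_{i,s_i}$ and $m_i:=m_{i,w}$, where $w$ is
$s_i$ without its last letter.
If $i$ is closed, set $m_i:=m_{i,s_i}$.
The {\it box} of the position is the set of inputs $(u,z)$ with
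 \[
   v(z_i-m_i\cdot u)\ \geq\ \gamma_i\quad\mbox{for active }i\,,\qquad
   z_i\ =\ m_i\cdot u\quad\mbox{for closed }i\,.
 \]
Initially every index is active, with the one-letter word $s_i=1$.
There are two moves at an active index $i$.
 \begin{itemize}
  \item To {\it skip}, increase the last letter of $s_i$ by one.
        This is possible unless that letter is $c$.
  \item To {\it accept}, declare the pair $(i,s_i)$ accepted.
        Then append the letter $1$ to $s_i$ if its length is less than $L$, and
        close $i$ otherwise.
 \end{itemize}
As $\gamma_{i,w}$ increases with $w$ and $u$ is real, each move replaces the box by a
non-empty subset.
Only finitely many moves can be made.

Suppose that all inputs in the box reach a node $\nu$.
Let $F$ be the field generated by the constants at $\nu$ and its ancestors.
Let $G\subset H$ be generated over $F$ by $t^{\gamma_{i,w}}$ and the entries of
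$\Delta_{i,w}$, for all pairs $(i,w)$ accepted so far.
The entries of the $m_i$ lie in $G$.
The adversary applies the following rules, updating $G$, for as long as one of
them applies.\smallskip

\noindent{\bf Rule A.}
Suppose that a non-trivial rational combination $\rho=\sum\rho_i\gamma_i$, over
the active indices, lies in $\Gamma(G)$.
Choose $i$ with $\rho_i\neq0$.
Skip at $i$ if this is possible, and otherwise accept at $i$.\smallskip

\noindent{\bf Rule B.}
Suppose that Rule A does not apply and that some polynomial $P\in F[U,Z]$ in $2c$
variables has non-constant sign on the box.
Substitute $Z_i=m_i\cdot U+Y_i$ for active $i$ and $Z_i=m_i\cdot U$ for closed
$i$.
This gives a non-zero polynomial
 \begin{equation}\label{Eq:expansion}
    Q(U,Y)\ =\ \sum_\beta Q_\beta(U)\,Y^\beta\,,\qquad\mbox{where}\quad Q_\beta\in G[U]\,.
 \end{equation}
Let $v(Q_\beta)$ be the least valuation of a coefficient of $Q_\beta$, and let
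$\gamma$ be the vector of the $\gamma_i$ for active $i$.
As Rule A does not apply, the numbers $v(Q_\beta)+\beta\cdot\gamma$ with
$Q_\beta\neq0$ are distinct.
Let $\alpha$ be the exponent for which this number is least.
Choose $i$ with $\alpha_i>0$ and accept at $i$.\smallskip

When neither rule applies, every polynomial over $F$ has constant sign on the box.
By quantifier elimination~\cite[\S5.2]{BCR98}, the set of inputs passing from $\nu$
to a given child is described by signs of such polynomials.
Thus the whole box passes to one child, and the adversary continues there.
The walk starts at the root and ends at a leaf.

\begin{lemma}\label{L:adversary}
 \
 \begin{enumerate}
  \item In Rule B we have $\alpha\neq0$, so that the rule can be carried out.
  \item At the end of the walk every index is closed.
  \item The adversary skips at most $T$ times.
  \item Rule B is applied at most $(T+c^2)/(c{-}1)$ times.
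 \end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~$\ref{T:lower}$]
 By Lemma~\ref{L:adversary}(2), exactly $cL$ pairs are accepted.
 If Rule A accepts $(i,w)$, then $w$ ends in the letter $c$, and the $c{-}1$ words
 differing from $w$ only in the last letter were skipped at $i$.
 By Lemma~\ref{L:adversary}(3), Rule A thus accepts at most $T/(c{-}1)$ pairs.
 With Lemma~\ref{L:adversary}(4), this gives $cL\leq(2T+c^2)/(c{-}1)$.
\end{proof}

\begin{rem}
 The bound of Theorem~\ref{T:lower} already holds for some arrangement with integer
 coefficients, so some dependence on $W$ is unavoidable in Theorem~\ref{T:integer}.
 Indeed, the proof shows that the arrangement~\eqref{Eq:hard} has no tree of
 depth less than that bound.
 By quantifier elimination, this property of the vectors $m_{i,w}$
 in~\eqref{Eq:hard} is decided by the signs of finitely many non-zero integer
 polynomials in their entries.
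 None of these polynomials vanishes at our entries, which are algebraically
 independent.
 The resulting strict inequalities have a solution over $\calR$, hence over $\R$,
 and hence over $\Q$.
\end{rem}

\subsection{Proof of Lemma~\ref{L:adversary}(1) and (2)}
Suppose that $\alpha=0$.
Dividing $Q_0$ by a coefficient of least valuation and taking residues gives a
non-zero polynomial over $\overline{H}$.
This does not vanish at $u$, so $v(Q_0(u))=v(Q_0)$.
For $(u,z)$ in the box, set $y_i:=z_i-m_i\cdot u$.
Then for all $\beta\neq0$,
 \[
    v\bigl(Q_\beta(u)y^\beta\bigr)\ \geq\ v(Q_\beta)+\beta\cdot\gamma\ >\ v(Q_0(u))\,.
 \]
Thus $P(u,z)=Q(u,y)$ has the sign of $Q_0(u)$ throughout the box.
This contradicts the choice of $P$ and proves (1).

For (2), suppose that $i$ is active at the end, and let $w$ be a word of length
$L$ with prefix $s_i$.
The box contains inputs with $z_i=m_{i,w}\cdot u$ and inputs with
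$z_i=m_{i,w}\cdot u+t^{\gamma_i}$.
These have different sign vectors, so they cannot reach the same leaf.\qed

\subsection{Proof of Lemma~\ref{L:adversary}(3)}
Let $F^*$ and $G^*$ be the final values of the increasing fields $F$ and $G$.
Each node has at most one constant, so $\trdeg F^*\leq T$.
As $cL$ pairs are accepted,
 \[
   \trdeg G^*\ \leq\ T+(c{+}1)cL\qquad\mbox{and}\qquad
   \trdeg\overline{G^*}\ \geq\ c\cdot cL\,.
 \]
By Abhyankar's Inequality, $\dim_\Q\Gamma(G^*)\leq T+cL$.

The space $\Gamma(G^*)$ contains the $cL$ numbers $\gamma_{i,w}$ of the accepted pairs,
as well as the combination $\rho$ that caused each skip.
We claim that these are linearly independent over $\Q$.
A skipped pair $(i,w)$ is never accepted, and $w$ is never again the word of $i$.
Thus $\gamma_{i,w}$ occurs in the combination that caused this skip, but in no
later combination.
In a linear relation, the earliest combination with a non-zero coefficient would
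therefore contribute a term that nothing cancels.
So a relation involves only accepted pairs, and then it is trivial.
This proves the claim, and shows that there are at most $T$ skips.\qed

\subsection{Proof of Lemma~\ref{L:adversary}(4)}
Let $m_1^*,\dotsc,m_c^*$ be the final values of the vectors $m_i$, and let $E$ be
the field generated over $F^*$ by their $c^2$ entries.
Then
 \begin{equation}\label{Eq:E}
    \trdeg\overline{E}\ \leq\ \trdeg E\ \leq\ T+c^2\,.
 \end{equation}
We show that if Rule B accepts $(i,w)$, then the ratios of the entries of
$\Delta_{i,w}$ are algebraic over $\overline{E}$.
Each such pair has $c{-}1$ ratios to the first entry, and all these ratios are
algebraically independent.
Together with~\eqref{Eq:E}, this will prove the assertion.

Consider the position in which Rule B accepts $(i,w)$, and keep the notation of
that rule.
For active $j$, all words accepted at $j$ from this moment on are at least $s_j$.
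Hence
 \[
    m_j^*-m_j\ =\ t^{\gamma_j}\lambda_j\,,
 \]
where the entries of $\lambda_j$ have non-negative valuation.
Let $\overline{\lambda}_j\in\R^c$ be its residue.
Then $\overline{\lambda}_i=\Delta_{i,w}$.
For closed $j$ we have $m_j^*=m_j$.

Let $Q^*=\sum_\beta Q^*_\beta(U)Y^\beta$ be obtained from $P$ as
in~\eqref{Eq:expansion}, with the same active indices but with $m_j^*$ in place
of $m_j$.
Its coefficients lie in $E$.
Replacing each $Y_j$ by $t^{\gamma_j}Y_j$ gives the identity
 \[
   \sum_\beta t^{\beta\cdot\gamma}Q^*_\beta(U)\,Y^\beta\ =\
   \sum_\beta t^{\beta\cdot\gamma}Q_\beta(U)\prod_j(Y_j+\lambda_j\cdot U)^{\beta_j}\,.
 \]
Divide by $t^{v(Q_\alpha)+\alpha\cdot\gamma}$.
All coefficients then have non-negative valuation, and on the right only the term
$\beta=\alpha$ has a non-zero residue.
This residue is
 \[
     g(U)\,\prod_j(Y_j+\overline{\lambda}_j\cdot U)^{\alpha_j}\,,
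     \qquad\mbox{where}\quad 0\neq g\in\R[U]\,.
 \]
Let $\alpha'$ be $\alpha$ with its $i$th entry decreased by one.
Comparing coefficients of $Y^{\alpha'}$ shows that a power of $t$ times
$Q^*_{\alpha'}$ has the non-zero residue $\alpha_i\,g(U)\,(\Delta_{i,w}\cdot U)$.

Now divide $Q^*_{\alpha'}\in E[U]$ by one of its coefficients of least valuation and
take residues.
We obtain a non-zero polynomial over $\overline{E}$ that is divisible in $\R[U]$
by $\Delta_{i,w}\cdot U$.
Its irreducible factors over the algebraic closure of $\overline{E}$ remain
irreducible over $\C$.
One of them is therefore proportional to $\Delta_{i,w}\cdot U$, as required.\qed

\subsection{Proof of Theorem~\ref{T:real}(1)}\label{S:upper}
We use the search for floors and ceilings of Ezra and Sharir~\cite{ES19,EHKS20},
with the sampling argument of Clarkson~\cite{Cl87}.
The saving comes from updating only the values of linear forms at $x$, since their
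coefficients are determined by the path in the tree.

Let $f_1,\dotsc,f_m$ be a list of linear forms from $\calA$.
Evaluate them at $x$ and change signs so that all values are non-negative.
Then do the following for $i=1,\dotsc,d$.
Scale the forms in the list by positive constants so that each has coefficient
$1$, $-1$, or $0$ at $x_i$.
For each $\sigma=\pm1$ that occurs, choose among the forms with coefficient $\sigma$
one whose value at $x$ is least.
Call it the {\it pivot} in slot $(i,\sigma)$, test whether it vanishes at $x$,
subtract it from the other forms with coefficient $\sigma$, and remove it from the
list.
The remaining forms are non-negative at $x$ and do not involve $x_1,\dotsc,x_i$.
The initial evaluation takes $O(md)$ nodes, and each of the $d$ steps takes $O(m)$.

Let $C$ be the set of points where every pivot has the same sign as at $x$.
The forms that remain after step $d$ are zero.
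Thus each original form $f_k$ is, up to sign, a non-negative combination of pivots,
and so it has constant sign on $C$.

The {\it signature} of this computation specifies which slots are empty.
For each other slot, it specifies the index $k$ from which the pivot arose, whether the
sign of $f_k$ was changed, and whether the pivot vanishes at $x$.
There are at most $(4m{+}1)^{2d}$ signatures.
A signature and the at most $2d$ original forms that it names determine all pivots,
by induction on $i$, and hence they determine $C$.

Draw $f_1,\dotsc,f_m$ from $\calA$ independently and uniformly.
Fix a signature and the forms that it names, and suppose that they give a set $C$
on which more than half of the forms in $\calA$ have non-constant sign.
The probability that all the other sampled forms have constant sign on $C$ is at most
$2^{2d-m}$.
For a suitable $m=O(d\log d)$ we have $(4m{+}1)^{2d}\,2^{2d-m}<1$.
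There is then a list for which, whatever the input, at most half of the forms in
$\calA$ have non-constant sign on $C$.

Thus $O(d^2\log d)$ nodes determine at least half of the signs at $x$.
We repeat this with the forms whose signs are still unknown.
After $\lfloor\log N\rfloor+1$ repetitions none is left.\qed

\end{document}
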